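\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbU}{\mathbb U}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\underline 1}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ai}{Ai}
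\begin{document}
\title[The infinite dimensional Ferrari--Spohn diffusion]{The infinite dimensional Ferrari--Spohn diffusion:\\ well-posedness, spectrum, and exact tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\la$-tilted line ensemble is an infinite stack of non-colliding Brownian lines above a hard wall, in which the $i$-th line pays $\la^{i-1}$ times the area below it. It is the conjectured scaling limit of the level lines of the $(2+1)$-dimensional Solid-On-Solid surface above a wall. With one line it reduces to the Ferrari--Spohn diffusion. With infinitely many it has been understood only as a Gibbs measure, and its representation as an infinite dimensional diffusion has been open since its construction by Caputo, Ioffe and Wachtel.

We solve this problem for every $\la>1$. We construct a renormalized ground state for infinitely many lines, and show that the associated stochastic differential equation has a unique strong solution from every initial configuration. The solution is a strong Feller diffusion whose stationary version is the $\la$-tilted ensemble. Its generator has purely discrete spectrum, with $\exp\big((\frac98+o(1))\log^2\Lambda/\log\la\big)$ eigenvalues below $\Lambda$. As applications, we find the decay of correlations and the upper tail of the top line up to a factor $1+o(1)$, and prove a Gumbel law for its maximum.
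\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper constructs the dynamics that generates the area tilted line ensemble, and uses it to turn the known bounds on the ensemble into exact asymptotics. We begin with some context.

The best understood ensembles of ordered random curves have two descriptions. One is a resampling rule, the Brownian Gibbs property of Corwin and Hammond \cite{CH}. The other is an equation of motion. For Brownian motions conditioned never to meet this is Dyson's equation, and its infinite particle versions have been solved by Tsai \cite{Ts}, by Osada and Tanemura \cite{OT}, and recently by Assiotis and Li \cite{AL}, among others. In those equations the drift is an explicit sum of pair interactions.

\medskip
\noindent\textbf{Level lines above a wall:} At low temperature, a Solid-On-Solid (SOS) surface above a floor in a box of side $L$ has order $\log L$ nested level lines \cite{CLMST}. They are pressed against the sides of the box by a force that grows geometrically from one line to the next. Caputo, Ioffe and Wachtel \cite{CIW18,CIW19} modeled them by Brownian lines with geometric area tilts, and constructed a stationary ensemble $\mu^0$ with infinitely many lines. This ensemble is the scaling limit of area tilted random walks \cite{Se,HKS}, and its scaling exponents have now been confirmed for the SOS model itself \cite{CHKS}.

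Caputo and Ganguly \cite{CG} proved that $\mu^0$ is the only uniformly tight Gibbs measure pinned to the wall, that it is mixing, and that its top line has the upper tail of the Ferrari--Spohn diffusion \cite{FS} on the logarithmic scale. The other Gibbs measures pinned to the wall were classified in \cite{BCG}. Ganguly and Winstein \cite{GW} proved exponential decay of correlations when the ratio $\la$ of consecutive tilts is large.

These results rest on resampling, and an equation of motion has been missing. With $n$ lines the ensemble is a diffusion \cite{IVW,DLZ}. Whether the same holds for $n=\infty$ is raised in \cite[Section 1]{CIW19} and \cite[Section 2.2]{CG}, and is recorded as open in \cite[Section 1.3]{GW}. There are three obstacles. The Gibbs property resamples only finitely many lines, so it does not by itself imply the Markov property. The drift of the $n$-line system is the logarithmic gradient of a ground state for which no formula is known. Finally, the ground state energy diverges exponentially in $n$.

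We overcome these obstacles for all $\la>1$, and obtain:
\begin{itemize}
\item A renormalized ground state, and with it a continuous drift for infinitely many lines.
\item Strong existence and uniqueness from every initial configuration, with $\mu^0$ as the stationary solution.
\item Discreteness of the spectrum, and the growth rate of the eigenvalues.
\item Exact asymptotics for the correlations, the upper tail and the maximum of the top line.
\end{itemize}
All of our results concern the continuum model. We do not address the convergence of SOS level lines to it.

\section{Setup and known facts}
Fix $\la>1$. Constants $c,C>0$ depend only on $\la$ unless indicated otherwise. The tilt of the top line is set to $1$, which loses nothing by Brownian scaling.

\subsection{The state space}
Let
\[
\bbS=\{x\in[0,\infty)^{\bbN}: x_1\ge x_2\ge\cdots\},
\]
with the product topology and the coordinatewise order. We write $|x|$ for the $\ell^2$ norm, $\one=(1,1,\dots)$, $x^{\le n}=(x_1,\dots,x_n)$ and $\theta x=(x_2,x_3,\dots)$. Finite vectors are regarded as points of $\bbS$ by appending zeros. Put
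\begin{gather*}
\bbA_n=\{x\in\bbR^n:x_1>\dots>x_n>0\},\qquad
\bbA_\infty=\{x\in\bbS:x_1>x_2>\cdots,\ x_k\to0\},\\
\bbU_k=\{x\in\bbS:x_1>\dots>x_{k+1}\}.
\end{gather*}
For $x,y\in\bbS$ and $i\ge k$ we have $y_i-x_i\le y_k-\lim_m x_m$. Hence
\begin{equation}\label{eq:usc}
x^{(j)}\to x\ \text{ in }\bbS\quad\Longrightarrow\quad \sup_i\,(x^{(j)}_i-x_i)_+\to0 .
\end{equation}

\subsection{Finitely many lines}
Let $V_n(x)=\sum_{i\le n}\la^{i-1}x_i$, and let $H_n=-\frac12\Delta+V_n$ on $\bbA_n$ with Dirichlet boundary conditions. This operator has discrete spectrum. Its lowest eigenvalue $E_n$ is simple, with a smooth positive eigenfunction $\Phi_n$ of unit $L^2$ norm. For $f\in L^2(\bbA_n)$ and $x\in\bbA_n$,
\begin{equation}\label{eq:ground}
e^{tE_n}e^{-tH_n}f(x)\to\langle f,\Phi_n\rangle\,\Phi_n(x),\qquad t\to\infty .
\end{equation}
In particular $\Phi_1(z)$ is a multiple of $\Ai(2^{1/3}(z-E_1))$. We set $E_0=0$ and $\Phi_0=1$.

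Let $B^1,B^2,\dots$ be independent standard Brownian motions, and let $b_n=\nabla\log\Phi_n$. From each $x\in\bbA_n$ the equation
\begin{equation}\label{eq:sden}
\mathrm dX_n^i=b_n^i(X_n)\dd t+\mathrm dB^i,\qquad 1\le i\le n,
\end{equation}
has a unique strong solution $X_n(\cdot\,;x)$, which never leaves $\bbA_n$. Its law on $[0,t]$ has density
\begin{equation}\label{eq:doob}
\frac{\Phi_n(\beta(t))}{\Phi_n(x)}\,e^{E_nt-\int_0^tV_n(\beta)}\,\ind\{\beta\in\bbA_n\text{ on }[0,t]\}
\end{equation}
with respect to that of a Brownian motion $\beta$ started at $x$. The semigroup $P^n_t$ is symmetric with respect to $\pi_n=\Phi_n^2\dd x$, and its generator is unitarily equivalent to $E_n-H_n$. Its Dirichlet form is $\cE_n(f)=\frac12\int|\nabla f|^2\dd\pi_n$. The domain of $\cE_n$ contains the bounded Lipschitz functions and has $C_c^\infty(\bbA_n)$ as a core.

\subsection{The stationary measure}
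Let $\mu_n^0$ be the law of the stationary solution of \eqref{eq:sden}. It is the limit, as $T\to\infty$, of $n$ Brownian bridges on $[-T,T]$ with zero boundary conditions, weighted by $\exp(-\int V_n)$ and conditioned to stay in $\bbA_n$; see \cite{DLZ} and \cite[Section 2.2]{CG}. The following is the only input we need on the infinite ensemble.

\begin{theorem}[{\cite[Theorems 1.3--1.5]{CIW19}}]\label{th:known}
As $n\to\infty$, $\mu_n^0$ converges weakly, in the topology of locally uniform convergence of each line, to a stationary law $\mu^0$ on continuous paths $\bbR\to\bbA_\infty$. Under $\mu^0$, given everything else, the top $k$ lines on a bounded interval are Brownian bridges weighted by $\exp(-\int V_k)$ and conditioned to stay ordered and above $X^{k+1}$.
\end{theorem}

Let $\pi$ be the law of $X(0)$ under $\mu^0$. For large $k$, the line $X^{k+1}$ stays below $\rho/2$ on $[-1,1]$ with positive probability. Resampling the top $k$ lines then shows that
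\begin{equation}\label{eq:supp}
\pi(x_1\le\rho)>0\qquad\text{for all }\rho>0 .
\end{equation}

\subsection{Scaling and removal of the top lines}
Let $Rx=\la^{1/3}\theta x$. If the top $k$ lines are deleted, the remaining ones, with tilts $\la^k,\dots,\la^{n-1}$, have ground state energy $\la^{2k/3}E_{n-k}$ and ground state proportional to $\Phi_{n-k}(R^kx)$. We write $Z_{n,k}(t;y)$ for the corresponding diffusion, driven by $B^{k+1},\dots,B^n$, and $\pi_{n,k}$ for its invariant law. Thus $Z_{n,k}(t;y)$ is a copy of $\la^{-k/3}X_{n-k}(\la^{2k/3}t;\la^{k/3}y)$. Our basic objects are
\[
\psi_n(x)=\la^{-(n-1)/6}\,\frac{\Phi_n(x)}{\Phi_{n-1}(Rx)},\qquad \delta_n=E_n-\la^{2/3}E_{n-1}.
\]
We set $\psi_n=0$ when $x_1\le x_2$. The normalization is such that $\pi_n(\mathrm dx)=\psi_n(x)^2\dd x_1\,\pi_{n,1}(\mathrm d\theta x)$. More generally, put
\[
\Psi_{n,k}(x)=\prod_{j=0}^{k-1}\psi_{n-j}(R^jx)\ \propto\ \frac{\Phi_n(x)}{\Phi_{n-k}(R^kx)},\qquad
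\delta_{n,k}=\sum_{j=0}^{k-1}\la^{2j/3}\delta_{n-j}=E_n-\la^{2k/3}E_{n-k}.
\]
Apply \eqref{eq:doob} to the lower $n-k$ lines in the Feynman--Kac formula for $\Phi_n$. For $x\in\bbA_n$ and $k<n$ this gives
\begin{equation}\label{eq:FK}
\Psi_{n,k}(x)=\bbE\Big[e^{\delta_{n,k}t-\int_0^tV_k(\beta)}\,\Psi_{n,k}(\beta(t),Z(t));\ \beta^1>\dots>\beta^k>Z^1\text{ on }[0,t]\Big],
\end{equation}
where $Z=Z_{n,k}(\cdot\,;\theta^kx)$ and $\beta$ is an independent Brownian motion started at $x^{\le k}$.

\subsection{Classical inequalities}\label{sec:classical}
A function $f\ge0$ on $\bbR^d$ is log-supermodular if $f(x\wedge y)f(x\vee y)\ge f(x)f(y)$ for all $x,y$. We use the following facts.
\begin{enumerate}
\item[(I1)] Log-concavity and log-supermodularity are preserved by integrating out variables \cite{BL,KR}.
\item[(I2)] (FKG) Under a log-supermodular probability density, increasing functions are nonnegatively correlated \cite{KR}.
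\item[(I3)] There is a universal $C_0$ such that every log-concave probability measure $\nu$ on $\bbR^d$, with mean $\bar x$, satisfies $\Var_\nu f\le C_0\int|x-\bar x|^2\dd\nu\int|\nabla f|^2\dd\nu$ for all Lipschitz $f$ \cite{KLS,Bo}.
\end{enumerate}

\section{Main results}

\subsection{The renormalized ground state}
Neither $E_n$ nor $\Phi_n$ has a meaningful limit, but the effect of adding one line on top does. Let $\mu'$ be the law of $\la^{-1/3}X(\la^{2/3}\cdot)$ under $\mu^0$, and $\pi'$ its one-time marginal. Let $\mathbf W$ be the Wiener measure with Lebesgue initial distribution.

\begin{theorem}[Ground state]\label{th:psi}
The limit $\delta=\lim_n\delta_n$ exists, and $E_1<\delta<\infty$. There is a bounded continuous function $\psi:\bbU_1\to(0,\infty)$ such that $\psi_n(x^{(n)})\to\psi(x)$ whenever $x^{(n)}\in\bbA_n$ converge to $x\in\bbU_1$. Moreover:
\begin{enumerate}
\item[(a)] For each $i$, the function
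\begin{equation}\label{eq:drift}
b^i(x)=\frac{\partial}{\partial x_i}\sum_{j=0}^{i-1}\log\psi(R^jx)
\end{equation}
is well defined and continuous on $\bbU_i$, and $b_n^i(x^{\le n})\uparrow b^i(x)$ for every $x\in\bbA_\infty$.
\item[(b)] On any time interval $[0,T]$,
\begin{equation}\label{eq:RG}
\mu^0(\mathrm dX)=\psi(X(0))\,\psi(X(T))\,e^{\delta T-\int_0^TX^1}\,\ind\{X^1>X^2\text{ on }[0,T]\}\ \mathbf W(\mathrm dX^1)\,\mu'(\mathrm d\theta X).
\end{equation}
\end{enumerate}
\end{theorem}

Formally, $b=\nabla\log\Phi$ with $\Phi=\prod_{j\ge0}\psi\circ R^j$. The single function $\psi$ thus plays for the whole stack the role that the Airy function plays for one line. Note that \eqref{eq:RG} also shows that the top line has a bounded density with respect to $\mathbf W$.

\subsection{The equation of motion}
\begin{definition}\label{def:sol}
Given $x\in\bbS$ and a realization of $B$, a \emph{solution from $x$} is a continuous path $Y:[0,\infty)\to\bbS$ with $Y(0)=x$ and $Y(t)\in\bbA_\infty$ for $t>0$, such that
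\begin{equation}\label{eq:isde}
Y^i(t)-Y^i(s)=\int_s^tb^i(Y(u))\dd u+B^i(t)-B^i(s),\qquad i\ge1,\quad 0<s<t.
\end{equation}
\end{definition}

The requirement $Y^k(t)\to0$, contained in the definition of $\bbA_\infty$, is the analogue of the asymptotic pinning condition of \cite{CG}. Nothing is required of the initial point. For instance, all lines may start on the wall, or all at the same positive height. Our main result is the following.

\begin{theorem}[The diffusion]\label{th:sde}
For every $x\in\bbS$, almost surely there is exactly one solution $X(\cdot\,;x)$ from $x$. It is adapted to $B$, and it is the increasing limit of the $n$-line diffusions driven by $B$. Moreover:
\begin{enumerate}
\item[(a)] The solutions preserve order and are $1$-Lipschitz in $x$ for the supremum norm.
\item[(b)] They form a strong Markov process on $\bbS$. For $t>0$ the transition probability $P_t(x,\cdot)$ is equivalent to $\pi$, and is continuous in $x$ in total variation.
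\item[(c)] The process is reversible with respect to $\pi$. Started from $\pi$, it has law $\mu^0$.
\end{enumerate}
\end{theorem}

\subsection{Spectrum and mixing}
Let $0=\gamma_{0,n}<\gamma_{1,n}\le\cdots$ be the eigenvalues of $H_n-E_n$.

\begin{theorem}[Spectrum]\label{th:spec}
There is an orthonormal basis $(g_j)_{j\ge0}$ of $L^2(\pi)$ with $P_tg_j=e^{-\gamma_jt}g_j$, where $0=\gamma_0<\gamma_1\le\gamma_2\le\cdots$ and $\gamma_j=\lim_n\gamma_{j,n}$. As $\Lambda\to\infty$,
\begin{equation}\label{eq:weyl}
\log\#\{j:\gamma_j\le\Lambda\}=\frac{9\,(\log\Lambda)^2}{8\log\la}+O(\log\Lambda\,\log\log\Lambda).
\end{equation}
In particular $P_t$ is trace class for every $t>0$.
\end{theorem}

\begin{corollary}\label{cor:mix}
\begin{enumerate}
\item[(a)] For every $x\in\bbS$, $P_t(x,\cdot)\to\pi$ in total variation.
\item[(b)] There is $a>0$ such that, under $\mu^0$, $\Cov(X^1(0),X^1(t))=(a+O(e^{-ct}))\,e^{-\gamma_1t}$.
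\item[(c)] Let $B$ be two-sided. As $s\to-\infty$, the solution started from $x$ at time $s$ converges in probability, at each time, to a process with law $\mu^0$ which does not depend on $x$ and is a function of the past increments of $B$.
\end{enumerate}
\end{corollary}

For comparison, \cite{GW} proves an exponential upper bound on the covariance and $\inf_n\gamma_{1,n}>0$ for large $\la$, and conjectures the covariance bound for all $\la>1$. Both statements follow from the above for every $\la>1$.

\subsection{Exact tail behavior}
Put $I(z)=\frac{4\sqrt2}{3}(z-\delta)_+^{3/2}$, with $\delta$ from Theorem \ref{th:psi}.

\begin{theorem}[Upper tail and maximum]\label{th:tail}
There is $K\in(0,\infty)$ such that, under $\mu^0$,
\begin{equation}\label{eq:tail}
\bbP(X^1(0)>z)=(1+o(1))\,\frac{K}{4z}\,e^{-I(z)},\qquad z\to\infty,
\end{equation}
and, for every $s\in\bbR$,
\begin{equation}\label{eq:gumbel}
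\lim_{T\to\infty}\bbP\Big(I\big(\max_{[0,T]}X^1\big)-\log(KT)\le s\Big)=\exp(-e^{-s}).
\end{equation}
\end{theorem}

Thus, far from the wall, the top line is a Ferrari--Spohn diffusion above an effective floor at height $\delta-E_1>0$. Its tail exceeds that of a single line by a factor $e^{(c+o(1))\sqrt z}$, which the logarithmic asymptotics of \cite[Theorem 3.1]{CG} do not detect. (The May 2023 version of \cite{CG} prints the constant $\frac{2\sqrt2}3$. That is the decay constant of $\Phi_1$, whereas the density is $\Phi_1^2$.) By \eqref{eq:gumbel},
\[
\max_{[0,T]}X^1=\Big(\frac{3\log T}{4\sqrt2}\Big)^{2/3}+\delta+o(1)\quad\text{in probability}.
\]
This is the sharp continuum counterpart of the order $L^{1/3}(\log L)^{2/3}$ found for the SOS model in \cite[Corollary 3]{CHKS}.

\subsection{Proof ideas}
Although $b_n$ is not explicit, its Jacobian is the generator of a killed Markov chain on the indices of the lines, as in the Helffer--Sj\"ostrand representation \cite{HS}. Copies of \eqref{eq:sden} driven by the same noise therefore obey a maximum principle, and they increase with $n$. This produces the limiting process before any drift has been defined. Monotone approximation was used for Dyson's equation in \cite{Ts}. An abstract Markov process can also be attached to any log-concave measure on a Hilbert space \cite{ASZ}, but that theory gives neither a drift nor a pathwise construction, and we do not use it.

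All of our quantitative bounds come from $\sup_n\delta_n<\infty$. We prove this by a variational form of the recursion of \cite{CIW18}, in which the top line is removed and the rest is rescaled. It implies that the stack falls to the wall instantly from any initial condition; related estimates for bridges appear in \cite{CG,BCG}. After that a dimension-free Harnack inequality applies. Formula \eqref{eq:FK} then exhibits $\psi_n$ as an average of solutions of a heat equation in finitely many variables, which gives the drift.

For the spectrum we cut the top $k$ coordinates into small cubes. On each cube $\pi_n$ is log-concave with small total variance, so functions of bounded energy are nearly constant there, uniformly in $n$. The tail is obtained by comparing $\psi$ with an Airy function.

\subsection{Organization of the article}
Section \ref{sec:coupling} sets up the coupling of finite systems, and Section \ref{sec:est} proves estimates uniform in $n$. Theorems \ref{th:psi} and \ref{th:sde} are proved in Section \ref{sec:limit}, Theorem \ref{th:spec} and Corollary \ref{cor:mix} in Section \ref{sec:spec}, and Theorem \ref{th:tail} in Section \ref{sec:tail}.

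\section{A synchronous coupling}\label{sec:coupling}
We will use an elementary comparison principle. Suppose that $D$ takes values in $\bbR^n$ and
\begin{equation}\label{eq:lin}
D'(t)=J(t)D(t)+f(t),
\end{equation}
where $J$ and $f$ are continuous, $f\ge0$, and $J$ has nonnegative off-diagonal entries. Then $D(s)\ge0$ implies $D(t)\ge0$ for $t\ge s$. If $J$ also has nonpositive row sums, the same is true of the inequality $D\ge-r\one$, for each $r\ge0$. The difference of two solutions of \eqref{eq:sden} with the same noise satisfies \eqref{eq:lin} with $f=0$ and with $J(t)$ the average of $\nabla b_n$ over the segment joining them.

\begin{lemma}\label{lem:drift}
\begin{enumerate}
\item[(i)] $\Phi_n$ is log-concave and log-supermodular. Hence $\nabla b_n$ is negative semidefinite and has nonnegative off-diagonal entries.
\item[(ii)] $\nabla b_n$ has nonpositive row sums.
\item[(iii)] $b_n^i(x^{\le n})\le b_{n+1}^i(x)$ for $x\in\bbA_{n+1}$ and $i\le n$.
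\item[(iv)] $\Psi_{n,k}(x)$ is nonincreasing in $\theta^kx$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we follow \cite{BL}. Let $f=\ind_{\bbA_n}e^{-|x|^2}$. Discretizing time in the Feynman--Kac formula writes $e^{-tH_n}f$ as a pointwise limit of integrals of products of Gaussian factors, exponentials of linear functions, and indicators of $\bbA_n$. Since $\bbA_n$ is convex and closed under $\wedge$ and $\vee$, the integrands are log-concave and log-supermodular. Now apply (I1) and \eqref{eq:ground}.

By (i) and \eqref{eq:lin}, solutions started from ordered points stay ordered. So the expectation of an increasing functional of $X_n(\cdot\,;x)$ is increasing in $x$. We combine this with \eqref{eq:ground} and \eqref{eq:doob} three times.

For (ii), let $H_n^r$ be the Dirichlet operator on $\bbA_n+r\one$, where $r>0$. Its ground state is $\Phi_n(x-r\one)$, and
\[
\frac{e^{tE_n}e^{-tH_n^r}\Phi_n(x)}{\Phi_n(x)}=\bbP\big(X_n^n(\cdot\,;x)>r\text{ on }[0,t]\big).
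\]
Hence $\Phi_n(x-r\one)/\Phi_n(x)$ is increasing in $x$. This says that $b_n(x-r\one)\ge b_n(x)$.

For (iii), apply $e^{-tH_{n+1}}$ to $\Phi_n(x^{\le n})e^{-x_{n+1}}$. The result is
\[
e^{-tE_n}\Phi_n(x^{\le n})\ \bbE\Big[e^{-\beta(t)-\la^n\int_0^t\beta};\ 0<\beta<X_n^n(\cdot\,;x^{\le n})\text{ on }[0,t]\Big],
\]
with $\beta$ an independent Brownian motion started at $x_{n+1}$. The expectation is increasing in $x^{\le n}$, and therefore so is $\Phi_{n+1}(x)/\Phi_n(x^{\le n})$.

For (iv), apply $e^{-tH_n}$ to $e^{-x_1}\Phi_{n-1}(Rx)$. The corresponding expectation is now over the event $\beta>Z^1_{n,1}(\cdot\,;\theta x)$, and is nonincreasing in $\theta x$. So the same is true of $\psi_n$. The claim for $\Psi_{n,k}$ follows by taking products.
\end{proof}

By Lemma \ref{lem:drift} and \eqref{eq:lin}, the solutions started from the rational points of $\bbA_n$ are $1$-Lipschitz in the starting point for the supremum norm, uniformly in time. They extend by continuity to all starting points in the closure of $\bbA_n$, and for each $x\in\bbA_n$ the extension agrees almost surely with the solution from $x$. For $x\in\bbS$ put $X_n(t;x)=X_n(t;x^{\le n})$, and treat $Z_{n,k}$ in the same way. Almost surely, for all $x,y\in\bbS$ and $r,t\ge0$,
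\begin{align}
x\le y+r\one\ &\Longrightarrow\ X_n(t;x)\le X_n(t;y)+r\one,\label{eq:F1}\\
X_n(t;x)&\le X_{n+1}(t;x),\label{eq:F2}\\
\theta^kX_n(t;x)&\le Z_{n,k}(t;\theta^kx).\label{eq:F3}
\end{align}
Indeed, for rational starting points the difference of the two processes satisfies \eqref{eq:lin} in each case. The sign of $f$ is given by Lemma \ref{lem:drift}(iii) for \eqref{eq:F2}, and by Lemma \ref{lem:drift}(iv) for \eqref{eq:F3}. Letting $t\to\infty$ in \eqref{eq:F2} shows that $\pi_n$ increases stochastically to $\pi$.

Write $X_{n,[s]}(t;x)$ for the process started from $x$ at time $s$. By pathwise uniqueness and continuity in $x$, for each $s$ we have almost surely the flow property $X_n(t;x)=X_{n,[s]}(t;X_n(s;x))$ for all $x$ and $t\ge s$.

The next lemma is Wang's Harnack inequality \cite{Wa}. We include the coupling proof of \cite{ATW} because the drift is singular.

\begin{lemma}\label{lem:harnack}
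For $x,y\in\bbS$, $t>0$ and bounded Borel $f$,
\begin{equation}\label{eq:harnack}
(P_t^nf(y))^2\le e^{|x-y|^2/t}P_t^n(f^2)(x),\qquad |P_t^nf(x)-P_t^nf(y)|\le\|f\|_\infty\big(e^{|x-y|^2/t}-1\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By continuity and approximation, we may take $f$ continuous and $x,y\in\bbA_n$. Let $X=X_n(\cdot\,;x)$. Let $Y$ start at $y$ and solve \eqref{eq:sden} with the additional drift $u=(X-Y)/(t-s)$ at time $s<t$, and set $u=0$ if and when $Y$ leaves $\bbA_n$. By log-concavity, $|X-Y|/(t-s)$ is nonincreasing, so $|u|\le|x-y|/t$. Let $G=\exp(-\int_0^tu\cdot\mathrm dB-\frac12\int_0^t|u|^2)$. Under $G\cdot\bbP$ the process $Y$ solves \eqref{eq:sden}. Hence it does not leave $\bbA_n$, and $Y(t)=X(t)$. Thus $P^n_tf(y)=\bbE[Gf(X(t))]$, with $\bbE G=1$ and $\bbE G^2\le e^{|x-y|^2/t}$. Both bounds follow from the Cauchy--Schwarz inequality.
\end{proof}

In particular $P_t^n(x,\cdot)\ll\pi_n$ for every $x$. By the flow property, even from a boundary point, $X_n$ almost surely lies in $\bbA_n$ and solves \eqref{eq:sden} at all positive times.

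\section{Confinement estimates}\label{sec:est}
All constants in this section are independent of $n$.

\begin{lemma}\label{lem:energy}
We have $0<\delta_n\le C$. For $0\le k<n$ and $f$ in the domain of $\cE_n$,
\begin{equation}\label{eq:hardy}
\la^k\int x_{k+1}f^2\dd\pi_n\le\cE_n(f)+C\la^{2k/3}\int f^2\dd\pi_n .
\end{equation}
Moreover $\pi_n(x_{k+1}^2)\le C\la^{-2k/3}$.
\end{lemma}

\begin{proof}
Freeze the first $k+1$ variables, and drop their kinetic energy and all of their potential energy except $\la^kx_{k+1}$. This gives the inequality of quadratic forms
\begin{equation}\label{eq:form}
H_n-E_n\ \ge\ \la^kx_{k+1}-\delta_{n,k+1}.
\end{equation}
Taking $k=0$ and testing on $\Phi_n$, we get $0<\pi_n(x_1)\le\delta_n$.

Conversely, fix $g\in C_c^\infty(0,\infty)$ with $\int g^2=1$, and test $H_n$ on $g(x_1-x_2)$ times the normalized ground state of the lower $n-1$ lines. The cross term in the kinetic energy vanishes because $\int gg'=0$. Hence
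\[
\delta_n\le\int\big(g'(z)^2+zg(z)^2\big)\dd z+\la^{-1/3}\pi_{n-1}(x_1)\le C+\la^{-1/3}\delta_{n-1}.
\]
So $\delta_n$ is bounded, $\delta_{n,k+1}\le C\la^{2k/3}$, and \eqref{eq:form} becomes \eqref{eq:hardy}. Finally, take $f=(\la^{k/3}x_{k+1})\wedge M$ in \eqref{eq:hardy}. Then $\pi_n(f^3)\le\frac12+C\pi_n(f^2)$, which bounds $\pi_n(f^2)$ uniformly in $k$ and $M$.
\end{proof}

The next estimate is what allows arbitrary initial conditions.

\begin{lemma}[Coming down]\label{lem:down}
For all $x\in\bbS$, $k\ge0$ and $t>0$,
\[
\bbE X_n^{k+1}(t;x)\le C\la^{-k/3}\Big(1+\frac{1+x_1^{3/2}}{t}\Big).
\]
\end{lemma}

\begin{proof}
Let $\xi\sim\pi_n$ be independent of $B$. Since $X_n(\cdot\,;0)\le X_n(\cdot\,;\xi)$, we have $\bbE X_n^1(t;0)\le C$.

We first raise only the top line. Let $e_1=(1,0,0,\dots)$ and $G_n(M,t)=\bbE X_n^1(t;Me_1)$. By \eqref{eq:doob} and \eqref{eq:form},
\[
\bbE\exp\Big(\int_0^tX_n^1(s;\xi)\dd s\Big)=\big\langle\Phi_n,e^{-t(H_n-E_n-x_1)}\Phi_n\big\rangle\le e^{\delta_nt}.
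\]
On $\{\xi_1\ge M\}$ we have $\xi\ge Me_1$, and this event has probability at least $\pi_1([M,\infty))\ge e^{-C(1+M^{3/2})}$. By \eqref{eq:F1} and Jensen's inequality, $\int_0^tG_n(M,s)\dd s\le Ct+C(1+M^{3/2})$. For $s\le t$, the trivial bound $X_n(s)\le X_n^1(s)\one$ and \eqref{eq:F1} give $G_n(M,t)\le G_n(M,s)+C$. Averaging over $s$,
\begin{equation}\label{eq:G}
G_n(M,t)\le C+C(1+M^{3/2})/t .
\end{equation}

Now we raise all the lines. By \eqref{eq:F1} and \eqref{eq:F3},
\[
X_n(s;M\one)\le Me_1+\big(X_n^1(s;0)+Z_{n,1}^1(s;M\one)\big)\one .
\]
Restarting at time $s$ and using \eqref{eq:F1} again, we find
\[
\bbE X_n^1(s+t;M\one)\le G_n(M,t)+C+\bbE Z^1_{n,1}(s;M\one).
\]
Put $f_j(s)=\bbE Z^1_{n,j}(s;M\one)$ for $0\le j<n$, and $f_n=0$. Rescaling the last inequality and \eqref{eq:G} yields
\[
f_j(s+t)\le f_{j+1}(s)+C\la^{-j/3}+C\la^{-j/2}(1+M^{3/2})/t .
\]
Iterate this from $j=k$ with time steps $t_j=(1-\la^{-1/4})\la^{-(j-k)/4}t$, whose sum over $j\ge k$ is $t$. The result is $f_k(t)\le C\la^{-k/3}(1+(1+M^{3/2})/t)$. Take $M=x_1$ and apply \eqref{eq:F1} and \eqref{eq:F3}.
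\end{proof}

\begin{lemma}\label{lem:short}
Let $\xi\sim\pi_n$ be independent of $B$. For $\rho,t>0$,
\begin{equation}\label{eq:short}
\bbP\Big(\max_{s\le t}|X_n^1(s;\xi)-\xi_1|>\rho\Big)\le4e^{-\rho^2/2t},\qquad
\bbP\Big(\max_{s\le t}X_n^1(s;0)>2\rho\Big)\le C_\rho\, e^{-\rho^2/2t}.
\end{equation}
\end{lemma}

\begin{proof}
We use the decomposition of Lyons and Zheng \cite{LZ}. By reversibility, $X_n(t-\cdot\,;\xi)$ solves \eqref{eq:sden} on $[0,t]$ with some Brownian motion $\hat B$. The drifts cancel in the identity
\[
2\big(X_n^1(s;\xi)-\xi_1\big)=B^1(s)+\big(\hat B^1(t-s)-\hat B^1(t)\big).
\]
Both terms on the right are Brownian motions in $s$, which proves the first bound. For the second, use $X_n(\cdot\,;0)\le X_n(\cdot\,;\xi)$ on the event $\{\xi_1\le\rho\}$. This event is independent of $B$, and its probability is at least $\pi(x_1\le\rho)$, which is positive by \eqref{eq:supp}.
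\end{proof}

By Lemma \ref{lem:energy} there is $r_0$ such that $\pi_n(|y|\le r_0)\ge\frac12$ for all $n$. Integrating the first bound in \eqref{eq:harnack} over this ball gives
\begin{equation}\label{eq:L2}
(P_t^nf(x))^2\le2e^{(|x|+r_0)^2}\pi_n(f^2),\qquad t\ge1 .
\end{equation}

\begin{lemma}\label{lem:sup}
We have $\|\psi_n\|_\infty\le C$.
\end{lemma}

\begin{proof}
Let $g(y)^2=\int\psi_n(z,y)^2\dd z$, so that $\pi_{n,1}(g^2)=1$. Use \eqref{eq:FK} with $k=t=1$, then Lemma \ref{lem:drift}(iv), and then the Cauchy--Schwarz inequality in $\beta(1)$:
\[
\psi_n(x)\le e^{\delta_n}\,\bbE\,\psi_n\big(\beta(1),Z_{n,1}(1;0)\big)\le e^{\delta_n}\,\bbE\,g\big(Z_{n,1}(1;0)\big).
\]
The right side is bounded by Lemma \ref{lem:energy}, \eqref{eq:L2} and scaling.
\end{proof}

\section{The infinite system}\label{sec:limit}

\subsection{The limiting flow}
Define $X(t;x)=X_\infty(t;x)=\sup_nX_n(t;x)$, and define $Z_{\infty,k}$ and $X_{[s]}$ similarly. By \eqref{eq:F1}, \eqref{eq:F2} and \eqref{eq:short}, these are almost surely finite for all $t$ and $x$. By monotone convergence, \eqref{eq:F1}, \eqref{eq:F3}, Lemma \ref{lem:down} and the second bound in \eqref{eq:short} hold for $n=\infty$. Let $P_t=P_t^\infty$ be the transition kernel of $X$.

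\begin{proposition}\label{pro:flow}
Let $x^{(j)}\to x$ and $y^{(j)}\to x$ in $\bbS$, and let $n_j\to\infty$, with $n_j=\infty$ allowed.
\begin{enumerate}
\item[(i)] $X_{n_j}(t;x^{(j)})\to X(t;x)$ in $\bbS$ for all $t$. For each $t>0$ the convergence holds in $\ell^2$ almost surely. The flow property holds for $X$.
\item[(ii)] If $\xi\sim\pi$ is independent of $B$, then $X(\cdot\,;\xi)$ has law $\mu^0$ on $[0,\infty)$.
\item[(iii)] The bounds \eqref{eq:harnack} and \eqref{eq:L2} hold for $n=\infty$. For $t>0$, $P_t(x,\cdot)$ is equivalent to $\pi$, and $\|P_t^{n_j}(x^{(j)},\cdot)-P_t^{n_j}(y^{(j)},\cdot)\|_{\rm TV}\to0$.
\item[(iv)] Almost surely, $X(\cdot\,;x)$ is continuous on $[0,\infty)$ and lies in $\bbA_\infty$ at all positive times, and each coordinate converges locally uniformly in time in (i).
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\e_j=\sup_i(x_i^{(j)}-x_i)_+$, which tends to $0$ by \eqref{eq:usc}. For fixed $m$ and large $j$,
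\begin{equation}\label{eq:sandwich}
X_m(t;x^{(j)})\le X_{n_j}(t;x^{(j)})\le X(t;x)+\e_j\one .
\end{equation}
Let $j\to\infty$ and then $m\to\infty$. For $M=\sup_jx_1^{(j)}$, the whole sequence is dominated by $X(t;M\one)$, which lies in $\ell^1$ almost surely by Lemma \ref{lem:down}. This gives convergence in $\ell^2$. The flow property follows by applying the convergence to the process restarted at time $s$, with $x^{(n)}=X_n(s;x)$.

(ii) Choose $\xi^{(n)}\sim\pi_n$, independent of $B$, with $\xi^{(n)}\to\xi$ almost surely. By (i), $X_n(t;\xi^{(n)})\to X(t;\xi)$ for all $t$, so the finite dimensional laws are those of $\mu^0$. The modulus of continuity of a pointwise limit is at most the lower limit of the moduli. Tightness of $(\mu_n^0)$ and Fatou's lemma therefore show that $X(\cdot\,;\xi)$ is continuous.

(iii) The bounds pass to the limit for bounded continuous $f$, and extend to Borel $f$ by approximation. By \eqref{eq:harnack}, the measures $P_t(y,\cdot)$ with $y\in\bbS\cap\ell^2$ are mutually equivalent. Since $\pi$ is invariant and carried by $\ell^2$, they are equivalent to $\pi$. The same holds for any $x\in\bbS$, because $X(t/2;x)\in\ell^2$. For the last claim, run the two processes with the same noise until time $t/2$. By (i) their $\ell^2$ distance then tends to $0$. Apply the second bound in \eqref{eq:harnack} for the remaining time.

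(iv) By (ii), (iii) and the flow property, for each $s>0$ the path is almost surely continuous and $\bbA_\infty$-valued on $[s,\infty)$. Continuity at time $0$ follows from
\[
X_i^i(t;x)\le X^i(t;x)\le x_i+Z^1_{\infty,i-1}(t;0)
\]
and \eqref{eq:short}. Locally uniform convergence follows from \eqref{eq:sandwich} and Dini's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{th:psi}}
We write $Z=Z_{\infty,1}$. By scaling, Proposition \ref{pro:flow} applies to $Z$ with $\pi'$ and $\mu'$ in place of $\pi$ and $\mu^0$.

\smallskip\noindent\emph{Step 1: compactness.} Fix $x\in\bbU_1$, and let $\tilde x\in\bbA_n$ lie in a small neighborhood of $x$. We have $Z_{n,1}^1(\cdot\,;\theta\tilde x)\le\tilde x_2+Z^1_{n,1}(\cdot\,;0)$. So by \eqref{eq:short} the event in \eqref{eq:FK}, with $k=1$, has probability tending to $1$ as $t\to0$, uniformly in $n$ and $\tilde x$. With Lemma \ref{lem:sup} this gives
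\[
\psi_n(\tilde x)=\bbE\,\psi_n\big(\beta(t),Z_{n,1}(t;\theta\tilde x)\big)+o(1),\qquad t\to0,
\]
with the same uniformity. For fixed $t$, Proposition \ref{pro:flow}(iii) and the smoothing by $\beta(t)$ show that the oscillation of this expectation tends to $0$ as $n\to\infty$ and the neighborhood shrinks. Hence the same is true of the oscillation of $\psi_n$.

By a diagonal argument over a countable dense set, every subsequence has a further subsequence along which $\delta_n\to\delta$ and
\[
\psi_n(x^{(n)})\to\psi(x)\qquad\text{whenever }\ \bbA_n\ni x^{(n)}\to x\in\bbU_1,
\]
for some $\delta$ and some bounded continuous $\psi\ge0$. We set $\psi=0$ outside $\bbU_1$.

\smallskip\noindent\emph{Step 2: identities for a limit point.} For $x\in\bbU_1$ we claim that
\begin{equation}\label{eq:FKinf}
\psi(x)=\bbE\Big[e^{\delta t-\int_0^t\beta}\,\psi\big(\beta(t),Z(t;\theta x)\big);\ \beta>Z^1(\cdot\,;\theta x)\text{ on }[0,t]\Big],
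\end{equation}
where $\beta$ starts at $x_1$. This follows from \eqref{eq:FK}, Proposition \ref{pro:flow}(iv) and bounded convergence, provided $\min_{[0,t]}(\beta-Z^1)\ne0$ almost surely. To see the latter, fix $s>0$ and condition on $Z$ and on the increments of $\beta$ after time $s$. Only one value of $\beta(s)$ makes the minimum over $[s,t]$ vanish. Now let $s\to0$.

By \eqref{eq:doob}, the identity \eqref{eq:RG} holds for $\mu_n^0$, with $\psi_n$, $\delta_n$ and the stationary law of $Z_{n,1}$ on the right. Test it against bounded continuous functions that vanish when $X^1(0)$ is large. The same limiting argument then proves \eqref{eq:RG}. In particular
\begin{equation}\label{eq:dens}
\pi(\mathrm dx)=\psi(x)^2\dd x_1\,\pi'(\mathrm d\theta x).
\end{equation}

\smallskip\noindent\emph{Step 3: uniqueness and positivity.} By \eqref{eq:dens}, two limit points $\psi$ agree almost everywhere for $\mathrm dx_1\otimes\pi'$, and are not almost everywhere zero. The law of $(\beta(t),Z(t;\theta x))$ is absolutely continuous with respect to this measure. So \eqref{eq:FKinf} shows first that the two values of $\delta$ agree, and then that the two functions agree everywhere. Thus the full sequences converge.

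Given $Z$, the law of $\beta(t)$ restricted to the event in \eqref{eq:FKinf} is equivalent to Lebesgue measure on $(Z^1(t),\infty)$. The law of $Z(t;\theta x)$ is equivalent to $\pi'$. Hence $\psi(x)>0$ for every $x\in\bbU_1$.

Write \eqref{eq:FKinf} at $t=1$ as $\psi=e^\delta\mathcal T\psi$. The operator $\mathcal T$ is symmetric for $\mathrm dx_1\otimes\pi'$, since $\mu'$ is reversible. Regard $\Phi_1$ as a function of $x_1$. Since $Z^1>0$, we have $\mathcal T\Phi_1<e^{-E_1}\Phi_1$ on $\bbU_1$. Therefore $\langle\psi,\Phi_1\rangle<e^{\delta-E_1}\langle\psi,\Phi_1\rangle$, and so $\delta>E_1$.

\smallskip\noindent\emph{Step 4: derivatives.} Fix $k$, $M$ and $\rho>0$. We show that each derivative of $\Psi_{n,k}$ in the first $k$ variables is bounded, uniformly in $n>k$, on
\[
\{x\in\bbA_n:\ x_1\le M,\ \ x_i-x_{i+1}\ge5\rho\text{ for }i\le k\}.
\]
Condition on the path $Z_{n,k}(\cdot\,;\theta^kx)$. Let $\sigma$ be the minimum of $1$ and the first time its top line exceeds $x_{k+1}+2\rho$. Let $v(s,z)$ be the conditional expectation of the functional in \eqref{eq:FK} over the time interval $[s,1]$, with $\beta(s)=z$. By Lemmas \ref{lem:energy} and \ref{lem:sup}, $v$ is bounded by a constant depending on $k$. No killing takes place in the cylinder $[0,\sigma)\times\{\max_i|z_i-x_i|<2\rho\}$, so there
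\[
\partial_sv+\tfrac12\Delta v=(V_k-\delta_{n,k})\,v .
\]
Interior parabolic estimates give $|\partial_z^\alpha v(0,z)|\le C_{\alpha,k,M,\rho}\,\sigma^{-|\alpha|/2}$ when $\max_i|z_i-x_i|<\rho$. By \eqref{eq:F1} and \eqref{eq:short}, all moments of $1/\sigma$ are bounded uniformly in $n$ and $x$. Since $\Psi_{n,k}(z,\theta^kx)=\bbE v(0,z)$, the claim follows.

Let $\Psi_k=\prod_{j<k}\psi\circ R^j$, and let $\bbA_n\ni x^{(n)}\to x\in\bbU_k$. The functions $z\mapsto\Psi_{n,k}(z,\theta^kx^{(n)})$ converge pointwise near $x^{\le k}$, and hence with all derivatives. So $\Psi_k$ is smooth in its first $k$ variables. Since $b_n^i=\partial_i\log\Psi_{n,i}$ and $\Psi_i>0$, we obtain
\begin{equation}\label{eq:bconv}
b_n^i(x^{(n)})\to b^i(x)\qquad\text{whenever }\ \bbA_n\ni x^{(n)}\to x\in\bbU_i .
\end{equation}
As this holds along every such sequence, $b^i$ is continuous on $\bbU_i$. The monotonicity in part (a) is Lemma \ref{lem:drift}(iii). \qed

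\subsection{Proof of Theorem \ref{th:sde}}
We first show that the limiting flow is a solution. Fix $0<s<t$. If $u_n\to u$ in $[s,t]$, then $X_n(u_n;x)\to X(u;x)\in\bbA_\infty$ by Proposition \ref{pro:flow}(iv). By \eqref{eq:bconv}, $b_n^i(X_n(\cdot\,;x))$ converges to $b^i(X(\cdot\,;x))$ uniformly on $[s,t]$. So \eqref{eq:isde} follows from \eqref{eq:sden}. Parts (a)--(c) are contained in \eqref{eq:F1} and Proposition \ref{pro:flow}. The strong Markov property follows from the continuity of the paths and of $x\mapsto P_t(x,\cdot)$, and reversibility is inherited from $\mu_n^0$.

It remains to prove uniqueness. The exceptional null sets below depend only on $x$. Let $Y$ be any solution from $x$.

\smallskip\noindent\emph{Lower bound.} At positive times, $D=Y^{\le n}-X_n(\cdot\,;x)$ satisfies \eqref{eq:lin} with $f^i=b^i(Y)-b_n^i(Y^{\le n})\ge0$. Since $D(0+)=0$, we get $D\ge0$. Thus $Y\ge X(\cdot\,;x)$.

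\smallskip\noindent\emph{Upper bound.} The drift obeys a maximum principle: for $y,z\in\bbA_\infty$,
\begin{equation}\label{eq:max}
y_i-z_i=\sup_j\,(y_j-z_j)=r\ge0\quad\Longrightarrow\quad b^i(y)\le b^i(z).
\end{equation}
Indeed, parts (i) and (ii) of Lemma \ref{lem:drift} give $b_n^i(y^{\le n})\le b_n^i((z+r\one)^{\le n})\le b_n^i(z^{\le n})$, and we let $n\to\infty$.

Fix a rational $s>0$, and let $\tilde X=X_{[s]}(\cdot\,;x)$ be our solution started from $x$ at time $s$. For $\eta>0$ and $u\in[s,t]$ put
\[
m(u)=\eta\vee\sup_i\big(Y^i(u)-\tilde X^i(u)\big).
\]
By Dini's theorem $Y^k\to0$ uniformly on $[s,t]$, so only finitely many indices contribute to $m$. Each difference $Y^i-\tilde X^i$ is continuous on $[s,t]$ and $C^1$ on $(s,t]$. By \eqref{eq:max}, its derivative is nonpositive whenever it attains the maximum. Hence $m$ is nonincreasing. Letting $\eta\to0$,
\[
Y(t)\le X_{[s]}(t;x)+\e(s)\one,\qquad \e(s)=\sup_i\,(Y^i(s)-x_i)_+ .
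\]
By \eqref{eq:usc}, $\e(s)\to0$ as $s\to0$. So every solution, including $X(\cdot\,;x)$, satisfies
\[
Y^i(t)\le U^i(t):=\liminf_{j\to\infty}X^i_{[1/j]}(t;x).
\]
On the other hand, by Fatou's lemma and continuity of paths,
\[
\bbE\arctan U^i(t)\le\lim_{j\to\infty}\bbE\arctan X^i(t-1/j;x)=\bbE\arctan X^i(t;x).
\]
Therefore, almost surely, $U(t)=X(t;x)$ for all rational $t>0$. This gives $Y=X(\cdot\,;x)$. \qed

\section{Spectrum and mixing}\label{sec:spec}
The main step is a finite rank approximation that is uniform in $n$. Norms in this section are those of $L^2(\pi_n)$ or $L^2(\pi)$.

\begin{lemma}\label{lem:cells}
For every large $\Lambda$ there are an integer $k$ and a finite family $\cQ$ of disjoint cubes in $\bbR^k$, whose interiors meet $\bbA_k$, such that
\[
\log|\cQ|\le\frac{9\,(\log\Lambda)^2}{8\log\la}+C\log\Lambda\,\log\log\Lambda
\]
and the following holds. Let $n>k$, and let $\Pi_n$ be the orthogonal projection in $L^2(\pi_n)$ onto the span of the functions $\ind\{x^{\le k}\in Q\}$, $Q\in\cQ$. Then, for $f$ in the domain of $\cE_n$,
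\begin{equation}\label{eq:cells}
\|f-\Pi_nf\|^2\le\frac{\cE_n(f)}{4\Lambda}+\frac{C\|f\|^2}{\log\Lambda}.
\end{equation}
\end{lemma}

\begin{proof}
Under $\pi_n$, given $x^{\le k}$, the law of $\theta^kx$ has density proportional to $\Psi_{n,k}^2$ with respect to $\pi_{n,k}$. This density is nonincreasing and $\pi_{n,k}$ is log-supermodular, by Lemma \ref{lem:drift}. So (I2) and Lemma \ref{lem:energy} give
\[
\pi_n\big(|\theta^kx|^2\,\big|\,x^{\le k}\big)\le\pi_{n,k}(|y|^2)\le C\la^{-2k/3}.
\]
If $Q$ is a cube of side $\e$, the measure $\nu=\pi_n(\cdot\,|\,x^{\le k}\in Q)$ is log-concave. By (I3), for some $C_1=C_1(\la)$,
\[
\Var_\nu f\le C_1\big(k\e^2+\la^{-2k/3}\big)\int|\nabla f|^2\dd\nu .
\]
Let $k$ be the least integer with $C_1\la^{-2k/3}\le1/(32\Lambda)$, and define $\e$ by $C_1k\e^2=1/(32\Lambda)$. Put $r_i=k^2\Lambda\la^{-(i-1)}$. Let $\cQ$ consist of the cubes of the grid $\e\mathbb Z^k$ that meet $\prod_{i\le k}[0,r_i]$ and whose interiors meet $\bbA_k$.

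These cubes contribute at most $\cE_n(f)/(8\Lambda)$ to $\|f-\Pi_nf\|^2$. By \eqref{eq:hardy} and $\la^{2k/3}\le C\Lambda$, their complement contributes at most
\[
\sum_{i\le k}\int_{\{x_i>r_i\}}f^2\dd\pi_n\le\frac{\cE_n(f)+C\Lambda\|f\|^2}{k\Lambda}.
\]
Since $k=\frac{3\log\Lambda}{2\log\la}+O(1)$, this proves \eqref{eq:cells}. Finally $r_i/\e\le Ck^{5/2}\la^{k-i}$, so $\log|\cQ|\le\frac12k^2\log\la+Ck\log k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spec}]
By Theorem \ref{th:sde}, $P_t$ is a strongly continuous self-adjoint semigroup on $L^2(\pi)$. Fix $\Lambda$, and let $\Pi$ be the analogue of $\Pi_n$ in $L^2(\pi)$. Iterating \eqref{eq:dens}, and using $\psi>0$ and \eqref{eq:supp}, we see that every $Q\in\cQ$ has positive $\pi$-measure and a null boundary. Hence, by Theorem \ref{th:known}, the matrix of $\Pi_nP_1^n\Pi_n$ in the basis of normalized indicators converges to that of $\Pi P_1\Pi$.

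Since $\cE_n(P_1^nf)\le\|f\|^2$, \eqref{eq:cells} gives $\|(1-\Pi_n)P_1^n\|\le\eta$, where $\eta=C(\log\Lambda)^{-1/2}$. For bounded continuous $f$,
\[
\|(1-\Pi_n)P_1^nf\|^2=\langle f,P_2^nf\rangle-\sum_{Q\in\cQ}\frac{\langle\ind_Q,P_1^nf\rangle^2}{\pi_n(Q)},
\]
and each term converges. So $\|(1-\Pi)P_1\|\le\eta$ as well. Thus $P_1^n$ and $P_1$ are within $2\eta$ of their compressions in operator norm. As $\eta$ is arbitrarily small, $P_1$ is compact, and by the min-max principle $e^{-\gamma_{j,n}}\to e^{-\gamma_j}$ for every $j$. Since every $P_1(x,\cdot)$ is equivalent to $\pi$, only constants are invariant, and so $\gamma_1>0$.

It remains to estimate $N_n(\Lambda)=\#\{j:\gamma_{j,n}\le\Lambda\}$ for large $n$. If $N_n(\Lambda)>|\cQ|$, there is a unit vector $f$ with $\Pi_nf=0$ and $\cE_n(f)\le\Lambda$. For large $\Lambda$ this contradicts \eqref{eq:cells}, which proves the upper bound in \eqref{eq:weyl}.

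For the lower bound, fix $k<n$. Let $w=C_2\la^{-k/3}$, with $C_2$ so large that $\pi_{n,k}(y_1\le w/2)\ge\frac12$. Let $\chi$ equal $1$ on $[0,w/2]$, vanish on $[w,\infty)$, and be linear in between. Consider the functions
\[
s_1(x_1)\cdots s_k(x_k)\ \chi(x_{k+1})\,\Phi_{n-k}(R^kx),
\]
where $s_i$ is one of the first $\lceil\la^{k-i}\rceil$ Dirichlet sine modes of the interval $(w\la^{k-i},w\la^{k-i+1})$. They belong to the form domain of $H_n$, and span a space of dimension at least $\la^{k(k-1)/2}$. On this space each of the top $k$ lines has kinetic energy at most $Cw^{-2}$ and potential energy at most $w\la^k$. The last two factors have energy at most $\la^{2k/3}E_{n-k}+Cw^{-2}\le E_n+Cw^{-2}$. By the min-max principle,
\[
N_n(Ck\la^{2k/3})\ge\la^{k(k-1)/2}.
\]
Taking $k=\frac{3}{2\log\la}(\log\Lambda-\log\log\Lambda)-O(1)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mix}]
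(a) Since $\gamma_1>0$, $P_tf\to\pi(f)$ in $L^2(\pi)$ for $f\in L^2(\pi)$, and hence in $L^1(\pi)$ for $f\in L^1(\pi)$. Apply this to the density of $P_1(x,\cdot)$.

(b) The covariance equals $\sum_{j\ge1}\langle x_1,g_j\rangle^2e^{-\gamma_jt}$. We must show that $x_1$ is not orthogonal to the eigenspace of $\gamma_1$. Bounded continuous increasing functions span a dense subspace, so one of them, $f$, has a nonzero projection $g$ on this eigenspace. The functions $e^{\gamma_1t}(P_tf-\pi(f))$ are continuous and increasing, and converge to $g$ in $L^2(\pi)$. By \eqref{eq:L2} they converge uniformly on $\ell^2$-bounded sets. So $g$ has an increasing, $\ell^2$-continuous version on $\bbS\cap\ell^2$.

Suppose that $\Cov_\pi(x_1,g)=0$, and let $\rho>0$. The FKG inequality passes from $\pi_n$ to $\pi$. Applying it to $x_1\wedge\rho$ and to $x_1-x_1\wedge\rho$ shows that $\Cov_\pi(x_1\wedge\rho,g)=0$. So $g$ has mean zero under the probability measure $\nu_\rho\propto(\rho-x_1)_+\,\pi$. By FKG again, $\nu_\rho$ is stochastically dominated by $\pi$, and it is carried by $\{x\le\rho\one\}$. Therefore
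\[
0=\nu_\rho(g)\le\int g(x\wedge\rho\one)\,\pi(\mathrm dx)\longrightarrow g(0),\qquad\rho\to0,
\]
by dominated convergence. Thus $g\ge g(0)\ge0$. Since $\pi(g)=0$, we get $g=0$, a contradiction.

(c) By the flow property and \eqref{eq:F1}, $X_{[s]}(t;0)$ increases as $s\downarrow-\infty$. By (a), its limit $S(t)$ has law $\pi$. By Proposition \ref{pro:flow}(i), $S(t)=X_{[s]}(t;S(s))$ for $s<t$, so $S$ has law $\mu^0$. Finally, $X_{[s]}(t;x)\ge X_{[s]}(t;0)$ and the two have the same limiting law, so their difference tends to $0$ in probability.
\end{proof}

\section{Upper tail and maximum}\label{sec:tail}
Let $h=\delta-E_1$ and $\varphi(z)=\Phi_1(z-h)$, a multiple of $\Ai(2^{1/3}(z-\delta))$. Let $Y$ be the Ferrari--Spohn diffusion above the floor $h$, which has drift $\varphi'/\varphi$ and invariant density $\varphi^2$. On $[\delta,\infty)$ we have $-Cz\le\varphi'(z)/\varphi(z)\le-c$. For $z\ge\delta$ and $y\in\bbS$, put
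\[
u(z,y)=\psi(z,y)/\varphi(z).
\]

\begin{proposition}\label{pro:airy}
The function $u$ is bounded, and there is a constant $c_*>0$ such that $u(z,\cdot)\to c_*$ in $L^1(\pi')$ as $z\to\infty$.
\end{proposition}

\begin{proof}
Let $z>m\ge\delta$. By \eqref{eq:FKinf} and the Markov property, the functional inside the expectation in \eqref{eq:FKinf} is a right-continuous martingale in $t$. It is bounded until $\beta$ hits $m$. Stop it there, and absorb the exponential weight into the law of $\beta$ by the one-line case of \eqref{eq:doob}. This gives
\begin{equation}\label{eq:u}
u(z,y)=\bbE\Big[u\big(m,Z(\tau;y)\big);\ Y>Z^1(\cdot\,;y)\text{ on }[0,\tau]\Big],
\end{equation}
where $Y$ starts at $z$, is independent of $Z$, and first hits $m$ at time $\tau$. Taking $m=\delta$ shows that $u$ is bounded.

Let $\bar u(z)=\pi'(u(z,\cdot))$. If $y\sim\pi'$, then $Z(\tau;y)\sim\pi'$ by independence. So \eqref{eq:u} shows that $\bar u$ is nonincreasing. Let $c_*$ be its limit. As $z\to\infty$, $\tau\to\infty$ in probability, by the lower bound on the drift of $Y$. By \eqref{eq:u} and Corollary \ref{cor:mix}(a), $\limsup_zu(z,y)\le\bar u(m)$ for all $y$ and $m$. Hence $(u(z,\cdot)-c_*)_+\to0$ in $L^1(\pi')$. Together with $\bar u(z)\to c_*$, this proves convergence in $L^1(\pi')$.

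To see that $c_*>0$, take $y\sim\pi'$ and split the path of $Y$ at its first visits to the levels $m+j$, $j\ge0$. The piece that ends at level $m+j$ stays above that level and has mean duration at most $C$. As $Z$ is stationary and independent of $Y$, the event in \eqref{eq:u} fails with probability at most
\[
C\sum_{j\ge0}\mu'\Big(\max_{[0,1]}Z^1\ge m+j\Big).
\]
This maximum has finite mean, by Lemmas \ref{lem:energy} and \ref{lem:short}. So we can fix $m$ such that the sum is at most $\frac14$ and $\pi'(y_1<m)\ge\frac34$. Since $\psi>0$ on $\bbU_1$, there is $\eta>0$ with $\pi'(u(m,\cdot)\ge\eta)\ge\frac12$. Then $\bar u(z)\ge\eta/4$ for all $z>m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tail}]
By \eqref{eq:dens} and Proposition \ref{pro:airy}, $X^1(0)$ has density $(c_*^2+o(1))\varphi(z)^2$ as $z\to\infty$. By the asymptotics of the Airy function, there is $K\in(0,\infty)$ such that
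\begin{equation}\label{eq:K}
c_*^2\,\varphi(z)^2\sim K(2z)^{-1/2}e^{-I(z)} .
\end{equation}
Since $I'(z)\sim2\sqrt{2z}$, integration gives \eqref{eq:tail}.

For the maximum we use an inequality of Aldous and Brown \cite{AB}, whose short proof we recall. Kill the process when $X^1$ reaches $M$. The killed semigroup $P_t^M$ is self-adjoint, and it is Hilbert--Schmidt because its kernel is dominated by that of $P_t$. Let $e^{-\kappa t}$ be its top eigenvalue, where $\kappa=\kappa(M)$, with a normalized eigenfunction $g\ge0$. Then
\[
e^{-\kappa t}\le\langle g,P_tg\rangle\le\pi(g)^2+(1-\pi(g)^2)e^{-\gamma_1t}.
\]
Letting $t\to0$ gives $\pi(g)^2\ge1-\kappa/\gamma_1$. Consequently
\begin{equation}\label{eq:AB}
(1-\kappa/\gamma_1)\,e^{-\kappa T}\le\bbP\Big(\max_{[0,T]}X^1<M\Big)\le e^{-\kappa T}.
\end{equation}
The upper bound shows that $\kappa(M)\to0$ as $M\to\infty$.

The same inequalities hold for the stationary process $Y$, with a rate $\kappa_Y(M)$ and with $\gamma_{1,1}$ in place of $\gamma_1$. Integrating them over $T$ shows that $1/\kappa_Y(M)$ is asymptotic to the mean time for $Y$ to reach $[M,\infty)$. This mean equals $2\int_h^M(\int_h^z\varphi^2)^2\varphi(z)^{-2}\dd z$, and so
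\begin{equation}\label{eq:kY}
\kappa_Y(M)\sim\sqrt{2M}\,\varphi(M)^2 .
\end{equation}

To compare the two rates, fix $T$. By \eqref{eq:RG}, on paths that stay above $M/2$, the law of $X^1$ on $[0,T]$ has density
\[
\bbE\Big[u\big(Y(0),Z(0)\big)\,u\big(Y(T),Z(T)\big);\ Z^1<Y\text{ on }[0,T]\ \Big|\ Y\Big],\qquad Z\sim\mu',
\]
with respect to the law of $Y$. By Proposition \ref{pro:airy}, this density tends to $c_*^2$ uniformly as $M\to\infty$. By Lemma \ref{lem:short}, which passes to $\mu^0$ by weak convergence, the probability that $X^1$ or $Y$ visits both $M/2$ and $M$ during $[0,T]$ is $O(e^{-cM^2/T})$. This is negligible compared with $e^{-I(M)}/M$. Hence
\[
\bbP\Big(\max_{[0,T]}X^1\ge M\Big)\sim c_*^2\ \bbP\Big(\max_{[0,T]}Y\ge M\Big),\qquad M\to\infty .
\]
By \eqref{eq:AB}, the left side lies between $(1-o(1))\kappa T$ and $\kappa(T+1/\gamma_1)$, and the analogous bounds hold for $Y$. Letting $M\to\infty$ and then $T\to\infty$ gives $\kappa(M)\sim c_*^2\kappa_Y(M)$. By \eqref{eq:K} and \eqref{eq:kY},
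\[
\kappa(M)\sim Ke^{-I(M)} .
\]
Finally, choose $M=M(T)$ with $I(M)=\log(KT)+s$. Then $T\kappa(M)\to e^{-s}$, and \eqref{eq:AB} gives \eqref{eq:gumbel}.
\end{proof}

\end{document}
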